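\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\ls{\mathfrak{ls}}
\newcommand\St{\mathrm{St}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Ext{\mathrm{Ext}}
\newcommand\cI{\mathcal{I}}
\newcommand\cL{\mathcal{L}}
\newcommand\cH{\mathcal{H}}
\newcommand\cA{\mathcal{A}}
\newcommand\sP{\mathsf{P}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Depth-graded motivic Lie algebras]{Homology of depth-graded motivic Lie algebras up to depth five, and koszulity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brown's homological conjecture (HC) predicts the homology of the depth-graded motivic Lie algebra and of three Lie algebras containing it. It implies the motivic Broadhurst-Kreimer (BK) conjecture. Enriquez and Lochak showed that once the predictions on $H_1$ and $H_2$ are granted, the rest of HC amounts to the koszulity of an algebra defined by period polynomials. We prove HC unconditionally in depth $\leq5$, in every weight and for all four Lie algebras. In particular, Brown's exceptional elements are motivic, and the motivic BK conjecture holds in depths 4 and 5. We deduce that, in all depths, the prediction on $H_2$ alone implies koszulity, the vanishing of the higher homology, and the whole motivic BK conjecture.
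\end{abstract}

\maketitle

\section*{Introduction}

\subsection{The background}
The motivic Lie algebra $\mathfrak{u^m}$ is free on generators $\sigma_3,\sigma_5,\ldots$. It embeds in the Grothendieck-Teichm\"uller Lie algebra $\mathfrak{grt}_1$ (\cite{B1}), which embeds in the double shuffle Lie algebra $\mathfrak{ds}_0$. The depth filtration produces Lie algebras bigraded by weight and depth,
\begin{equation}\label{four}
\mathfrak{d}:=\mathrm{gr}_{dpth}(\mathfrak{u^m})\subset\mathrm{gr}_{dpth}(\mathfrak{grt}_1)\subset\mathrm{gr}_{dpth}(\mathfrak{ds}_0)\subset\ls,
\end{equation}
where $\ls$ is defined by the linearized double shuffle equations. (The first inclusion is now known to be an equality, see \cite{W2}; we do not use this.) The BK conjecture (\cite{BK,B2}) for one of these Lie algebras $\mathfrak a$ says that the Hilbert series of $U(\mathfrak a)$ is
\begin{equation}\label{BK}
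\frac1{1-\mathbb Ot+\mathbb St^2-\mathbb St^4},\qquad \mathbb O=\frac{s^3}{1-s^2},\quad\mathbb S=\frac{s^{12}}{(1-s^4)(1-s^6)}.
\end{equation}
For $\mathfrak a=\mathfrak d$, this series counts depth-graded motivic multizeta values modulo $\zeta^{\mathfrak m}(2)$.

Brown derived (\ref{BK}) from a conjecture $\mathrm{HC}(\mathfrak a)$, whose parts i), ii), iii) describe $H_1(\mathfrak a)$, $H_2(\mathfrak a)$ and $H_{\geq3}(\mathfrak a)$. Enriquez and Lochak \cite{EL} proved that i) and ii) together amount to a presentation of $\mathfrak a$. They also proved that, under i) and ii), part iii) is equivalent to the koszulity of a quadratic algebra $U(\mathfrak M_0)$.

These conjectures hold in depth $\leq3$ by the work of Goncharov \cite{G1,G2}, who related $\ls$ to the Voronoi complexes of $\GL_2(\Z)$ and $\GL_3(\Z)$. He carried this comparison to rank 4 in \cite{G3}, and Horozov \cite{Ho} computed the corresponding cohomology of $\GL_4(\Z)$. Together, these two works control the homology of $\ls$ in depth 4. They do not tell which elements of depth 4 are motivic, nor whether Brown's exceptional elements are independent modulo commutators. To our knowledge these two questions, the motivic BK conjecture in depth 4, and all the conjectures in depth 5 had been settled only in bounded weight; see \cite{B2,B3,Li}.

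\subsection{Contents of the paper}
We prove two results. First, $\mathrm{HC}(\mathfrak a)$ holds in depth $\leq5$ and in all weights, and the four Lie algebras (\ref{four}) coincide in this range (Theorem \ref{thm:five}). Second, in arbitrary depth, $\mathrm{HC}(\mathfrak a)$ ii) by itself implies part iii), the koszulity of $U(\mathfrak M_0)$, and all of $\mathrm{HC}(\mathfrak d)$ (Theorem \ref{thm:main}). Thus the statements shown in \cite{EL} to be equivalent under i) and ii) are true under ii) alone. We do not prove HC, or koszulity, unconditionally in depth $\geq6$.

Section \ref{sec1} fixes the notation. In Section \ref{sec2} we extend Goncharov's comparison to rank 5, and in Section \ref{sec3} we bound the relevant cohomology of $\GL_n(\Z)$; in both sections, only rank 5 is new. Section \ref{sec4} treats the generators of depth 4. Hecke operators reduce the two questions above to the nonvanishing of $L(f,k-3)$ and $L(f,k-1)$ for eigenforms $f$ of weight $k$. The two theorems are obtained in Sections \ref{sec5} and \ref{sec6}.

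\section{Depth-graded Lie algebras}\label{sec1}

We describe $\ls$ in terms of lattices, then recall the facts on period polynomials and the conjecture with which we are concerned. Vector spaces and group representations are over $\Q$.

\subsection{The Lie algebra $\ls$}
Let $L$ be a lattice of rank $n$. Set $G_n:=\GL(L)$, and let $S(L)=\bigoplus_aS^a(L)$ be the symmetric algebra of $L\otimes\Q$. A {\it polygon} is a sequence $(y_0,\ldots,y_n)$ in $L$ such that the $x_i:=y_i-y_0$, $i\geq1$, form a basis. Its {\it sides} are the $u_i:=y_i-y_{i-1}$, $i\in\Z/(n+1)$.

Let $\mathcal F(L)$ be spanned by symbols $[y_0,\ldots,y_n]$ which are invariant under translations, under $y\mapsto-y$ and under cyclic permutations, and are multiplied by $(-1)^{n-1}$ under reversal. This is a projective $G_n$-module. Let $\mathcal D(L)$ be its quotient by the shuffle relations in $x_1,\ldots,x_n$ and the shuffle relations in $u_1,\ldots,u_n$. Given the first two invariances, these relations imply the dihedral symmetry, by the antipode formula. For $n\leq2$ one has $\mathcal D=\mathcal F$.

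Set $\mathfrak k_n:=\Hom_{G_n}(\mathcal D(L),S(L))$, a map with values in $S^a$ having weight $a+n$ and depth $n$. By \cite{B2}, Section 6 (see also \cite{G2}),
$$\mathfrak k=\ls\oplus\Q\sigma_1,$$
where $\sigma_1$ is the constant of depth 1 and is central. On dihedrally symmetric arguments, the Ihara bracket $\{,\}$ is, up to a global sign, the transpose of
\begin{equation}\label{delta}
\delta[y_0,\ldots,y_n]=\sum_{\rm cyclic}\ \sum_{0<j<n}[y_0,\ldots,y_j]\wedge[y_j,\ldots,y_n].
\end{equation}
The notation $[k,n]$ refers to the part of weight $k$ and depth $n$.

\subsection{Period polynomials}\label{sub:per}
Let $\St(L)$ be the Steinberg module, spanned by the apartments $\langle v_1,\ldots,v_n\rangle$. For even $k\geq4$, the space of even period polynomials is $\tilde\sP_k=\Hom_{G_2}(\St,S^{k-2})$. We write its elements as $p(X,Y)=\sum\lambda_{ij}X^{2i}Y^{2j}$. This space is the weight $k$ part of the kernel of $\Lambda^2\mathfrak k_1\to\mathfrak k_2$. The condition $p(1,0)=0$ defines a hyperplane $\sP_k$, whose dimension $\nu_k$ is that of the space of cusp forms of weight $k$. Set $\sP:=\bigoplus\sP_k$.

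We use the following classical facts (\cite{Z}). A basis of Hecke eigenvectors of $\tilde\sP_k\otimes\mathbb C$, with distinct systems of eigenvalues, consists of $r_\infty=X^{k-2}-Y^{k-2}$ and of the even period polynomials $r_f$ of the cuspidal eigenforms. The coefficients of $X^{k-2}$ and $X^{k-4}Y^2$ in $r_f$ are nonzero multiples of $L(f,k-1)$ and $L(f,k-3)$. They do not vanish, since the Euler product converges at these points. Set $p_f:=r_f-r_f(1,0)r_\infty$. Evaluating
$$T_2r=r(X,2Y)+r(2X,Y)+r(2X,X+Y)+r(X+Y,2Y)$$
at $(1,0)$ gives
\begin{equation}\label{manin}
p_f(2,1)=(a_2(f)-1-2^{k-1})\,r_f(1,0)\neq0.
\end{equation}

\subsection{The homological conjecture}\label{sub:HC}
Up to sign, Brown's exceptional element attached to $p\in\sP$ is
\begin{equation}\label{def:e}
\mathsf e(p)=\sum_{i\in\Z/5}\Big(\frac{p(u_i,u_{i+2})}{u_iu_{i+2}}+u_{i+3}\frac{p(u_i,u_{i+1})}{u_iu_{i+1}(u_i+u_{i+1})}\Big)\in\ls_4.
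\end{equation}
Write $\sP\{n\}$ for a copy of $\sP$ placed in depth $n$. As in \cite{EL}, set $\mathfrak M_0:=\mathbb L(\ls_1)/(\sP\{2\})$ and $\mathfrak M:=\mathfrak M_0*\mathbb L(\sP\{4\})$, and let $\varphi:\mathfrak M\to\ls$ be the morphism defined by $\mathsf e$. For $\mathfrak a$ in (\ref{four}), the conjecture $\mathrm{HC}(\mathfrak a)$ reads:
\begin{enumerate}
\item[i)] $H_1(\mathfrak a)\simeq\ls_1\oplus\sP\{4\}$, compatibly with the maps to $H_1(\ls)$;
\item[ii)] the map $\sP\{2\}\to H_2(\mathfrak a)$ is bijective;
\item[iii)] $H_i(\mathfrak a)=0$ for $i\geq3$.
\end{enumerate}
It is known in depth $\leq2$. It is also known in weight $\leq9$, where $\ls$ has the basis $x^2,x^4,x^6,x^8,\{x^2,x^4\}$ (\cite{IKZ,B2}).

\section{Voronoi complexes in rank at most five}\label{sec2}

The aim of this section is to resolve $\St(L)$ by a complex dual to the Chevalley complex of $\mathfrak k$. We sort the Voronoi cells into graphic cells, non-unimodular cells, and three remaining types.

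\subsection{Irreducible cells}\label{sub:irr}
A {\it cell} of $L$ is the set of minimal vectors, up to sign, of a positive definite form on $L$, provided that these vectors span $L\otimes\Q$. Its degree is the dimension of the cone generated by their squares. The oriented cells span the Voronoi complex $\mathcal V(L)$, whose homology is $\St(L)$, placed in degree $n$ (\cite{LS,AGM}). Every cell is a face of a perfect one. For $n\leq5$ the perfect forms are $A_n$, $D_4$, $D_5$ and $A_5^{+3}$ (\cite{Ma}).

If $L=L_1\oplus L_2$, the cells contained in $L_1\cup L_2$ are the unions of a cell of $L_1$ and a cell of $L_2$. This defines a product, as in \cite{BCGP}. The projectors attached to two decompositions of one cell commute, so each cell factors uniquely into irreducible cells. Let $\cI(L)$ be the quotient of $\mathcal V(L)$ by the reducible cells, and set $\cL(L):=H_{2n-1}(\cI(L))$. Let $(\Lambda^i\cL)(L)$ be the sum of the spaces $\cL(L_1)\wedge\cdots\wedge\cL(L_i)$ over the unordered decompositions $L=L_1\oplus\cdots\oplus L_i$.

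Suppose that, for all ranks $r\leq n$,
\begin{equation}\label{van}
H_m(\cI(\Z^r))=0\quad\text{for }m<2r-1.
\end{equation}
Filter $\mathcal V(L)$ by the number of irreducible factors. By induction on $n$, the graded piece with $i\geq2$ factors has homology $(\Lambda^i\cL)(L)$, in degree $2n-i$. Since $\mathcal V(L)$ has homology only in degree $n$, it follows that $H_m(\cI(L))=0$ for $m\geq2n$ as well. The spectral sequence then reduces to an exact sequence
\begin{equation}\label{res}
0\to\cL(L)\xrightarrow{\delta}(\Lambda^2\cL)(L)\to\cdots\to(\Lambda^n\cL)(L)\to\St(L)\to0.
\end{equation}

\subsection{Polygons}
Following \cite{G2}, define chains $T$ by $T(y_0,y_1)=\langle y_1-y_0\rangle$ and
$$T(y_0,\ldots,y_n)=\langle y_n-y_0\rangle\wedge\sum_{0<j<n}T(y_0,\ldots,y_j)\wedge T(y_j,\ldots,y_n).$$
This is the signed sum of the triangulations of the polygon. It has the symmetries of $\mathcal F(L)$, because a product of three odd elements is cyclically invariant. In its boundary, the terms omitting a diagonal cancel in pairs, and the terms omitting a side give (\ref{delta}). So each polygon has a class in $\cL(L)$. Moreover, every linear relation between these classes is satisfied by all iterated brackets of elements of $\mathfrak k_1$.

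Call {\it family} the set of $n!$ polygons obtained from a given one by permuting $x_1,\ldots,x_n$, or else by permuting $u_1,\ldots,u_n$. Embed $L$ in $\mathbb R$. Choose even real polynomials $f_i$ equal to 1 at $\pm x_i$ (resp.\ $\pm u_i$) and to 0 at the other sides and diagonals occurring in the family. A Lie monomial containing each $f_i$ once only sees those terms of (\ref{delta}) whose two lattices are spanned by subsets of the $x_i$ (resp.\ $u_i$). These terms form the deconcatenation cobracket. So the value of the monomial on a polygon of the family is, up to a global sign, the coefficient of the corresponding word. As shuffles span the orthogonal of the Lie elements, we obtain:

\begin{lemma}\label{lem:fam}
Every relation in $\cL(L)$ between the polygons of one family is a combination of shuffle relations. In particular, a family spans a space of dimension at least $(n-1)!$.
\end{lemma}

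\subsection{Graphic cells}
A cell is {\it graphic} if it consists of differences of vertices of a polygon. It is then the edge set of a simple graph on $n+1$ vertices, and it is irreducible iff this graph is 2-connected. For $n\leq2$ the only irreducible cells are the chains $T$, so let $n\geq3$. Let $\cI^{gr}\supset\cI'\supset\cI''$ be the subcomplexes of $\cI$ spanned by the graphic cells, by those which are not 3-connected, and by those which are outerplanar. These conditions depend only on the matroid of the cell.

We claim that $\cI'/\cI''$ is acyclic. For a graph $X$, let $\Theta(X)$ be the set of pairs of vertices joined by three internally disjoint paths of length $\geq2$. Call such a pair a {\it hinge} if it disconnects $X$. Viewed as sets of lines of $L$, both sets depend only on the cell. Indeed, $\Theta(X)$ can be read from the circuits, and a line of $\Theta(X)$ is a hinge iff $X$ becomes reducible modulo this line. By Tutte's decomposition into 3-connected graphs, cycles and bonds (\cite{Ox}), a 2-connected graph has no hinge iff it is 3-connected or outerplanar.

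Adding or removing the edge between the two vertices of a hinge preserves 2-connectedness, $\Theta(X)$, and the set of hinges. Indeed, no two other vertices separate these two; and a theta subgraph using this edge, with another pair of branch vertices, can be rerouted through a component which it does not meet. Deleting an arbitrary edge can only shrink $\Theta(X)$, and if $\Theta(X)$ is unchanged, it can only enlarge the set of hinges. Filter $\cI'/\cI''$ by the sizes of these two sets. The graded complex splits according to the sets themselves, and each summand is a cone with apex any one of its hinges. This proves the claim. The same proof applies to the graphs on a fixed set of vertices. (Compare the reduction to 3-connected graphs in \cite{W1}.)

An outerplanar cell has a unique Hamiltonian circuit $u_0,\ldots,u_n$, and its other vectors correspond to compatible splittings of this circuit. So $\cI''$ is a direct sum, over the circuits, of shifted chain complexes of the space of trees with $n+1$ leaves. This space is a wedge of $(n-1)!$ spheres of dimension $n-3$ (\cite{V}). Hence $H(\cI')=H(\cI'')$ lies in degree $2n-1$. By Lemma \ref{lem:fam} it is spanned by polygons, and its relations are generated within families. On a fixed set of vertices, the diagonals of each Hamiltonian circuit form the sphere dual to the associahedron, so the homology is spanned by the polygons with these vertices.

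By Whitney's theorem, a 3-connected cell determines its vertices up to translation and sign. So $\cI^{gr}/\cI'$ is a sum of copies of the complex of 3-connected graphs on $n+1$ vertices. By Jonsson's theorem \cite{J}, the homology of this complex is carried by graphs with $2n$ edges. The connecting map sends each copy to relations within one family. With Lemma \ref{lem:fam}, this gives:

\begin{lemma}\label{lem:gr}
One has $H_m(\cI^{gr})=0$ for $m<2n-1$. The polygons span $H_{2n-1}(\cI^{gr})$, and sending each polygon to its symbol defines a map $H_{2n-1}(\cI^{gr})\to\mathcal D(L)$.
\end{lemma}

\subsection{Non-unimodular cells}\label{sub:non}
A cell is {\it unimodular} if each basis of $L\otimes\Q$ contained in it is a basis of $L$. View the minimal vectors $e_i\pm e_j$ of $D_n$ as the edges of a signed graph. A basis with $c$ connected components has index $2^{c-1}$. So a face is not unimodular iff it contains two disjoint unbalanced cycles, a digon $\{e_i+e_j,e_i-e_j\}$ being such a cycle. A face containing two disjoint digons contains all twelve edges on their four vertices, because the three pairs of digons have the same sum of squares. In rank $\leq4$, the only non-unimodular cell is therefore $D_4$, of degree 10.

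Let $n=5$. Call {\it core} a set of five vectors which generate a sublattice of index 2 and whose half-sum lies in $L$. We list the non-unimodular cells and their cores.

$\bullet$ The cell $A_5^{+3}$ is the simplex on the vectors $v_{ij}=e_i+e_j$ of $\Z^6/\Z(e_1+\cdots+e_6)$, which we view as the edges of $K_6$; they generate $L$. Five independent edges form one tree, with colour classes of sizes $\alpha$ and $\beta$, and $c\leq1$ components with an odd cycle. Their index is $2^{c-1}|\alpha-\beta|$. It exceeds 1 only for the six stars, which are cores. In particular, cores are cells. Four stars cover 14 edges.

$\bullet$ In a face of $D_5$ whose digons meet pairwise, a core is a digon together with the opposite triangle, when the latter is present and unbalanced. Four cores require four digons at one vertex and the six remaining edges. These 14 vectors have independent squares.

$\bullet$ Any other proper face of $D_5$ consists of a copy of $D_4$ and $j\leq4$ simple edges to the fifth vertex. It has degree $10+j$ and contains $\binom j2$ cores. It is reducible if $j=1$.

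As cores are irreducible, the cells containing a core are exactly the irreducible non-unimodular cells. They span the quotient $\mathcal N$ of $\cI$ by its unimodular subcomplex $\cI^{uni}$. Moreover, a cell with at least four cores has degree $\geq14$.

Let $\mathcal N^r$ be the direct sum, over the sets of $r$ cores, of the quotient complexes of $\mathcal V$ spanned by the cells containing these cores. Each nonzero summand is the open star of a cell. It computes the local homology of a 15-dimensional manifold, so it has homology only in degree 15. The \v Cech sequence
$$0\to\mathcal N\to\mathcal N^1\to\mathcal N^2\to\mathcal N^3\to\mathcal N^4$$
is exact, and $\mathcal N^4$ vanishes in degrees $\leq13$. Hence $H_m(\mathcal N)=0$ for $m\leq10$, so that
\begin{equation}\label{uni}
H_m(\cI^{uni})=H_m(\cI)\quad\text{for }m\leq9.
\end{equation}

\subsection{The three remaining types}\label{sub:three}
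Unimodular cells are simplicial, and their orbits correspond to the simple regular matroids (\cite{MV}). By Seymour's theorem, a regular matroid with at most ten elements is graphic, cographic, or $R_{10}$ (\cite{Ox}). A cographic cell is the edge set of a graph $\Gamma$ in $L=H^1(\Gamma,\Z)$, and it is graphic iff $\Gamma$ is planar.

It follows that $\cI^{gr}=\cI$ in degrees $\leq8$ if $n\leq4$, and that $\cI^{gr}=\cI^{uni}$ in degrees $\leq9$ if $n=5$. In rank 5 and degree 10, the non-graphic cells of $\cI^{uni}$ are $R_{10}$ and the cographic cells of two graphs. These are obtained from $K_{3,3}$, with vertices $a_i,b_j$, by doubling an edge (graph $\Gamma_1$) or by adding the edge $a_1a_2$ (graph $\Gamma_2$).

Let $\psi:H_9(\cI^{gr})\to S^a(L)$ be equivariant, with $a>0$. For $X$ of one of these three types, set $F_X:=\psi(\partial X)$. We show that $F_X=0$. Each 10-cycle of $\cI^{uni}$ gives a relation between the $F_X$, and each $F_X$ is invariant up to sign under the stabilizer of $X$.

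\subsubsection{The graph $\Gamma_1$}
Subdivide an edge of $K_{3,3}$ and double one of the halves. The only irreducible non-planar contraction of this graph along an edge is $\Gamma_1$, and it occurs once. Hence $F_{\Gamma_1}=0$.

\subsubsection{The graph $\Gamma_2$}
In $K_{3,3}$, subdivide $a_2b_1$ by a vertex $m$ and join $m$ to $a_1$. This graph has the involution $\iota=(m\,b_1)(a_2\,a_3)$. Contracting $mb_1$ gives $\Gamma_1$, contracting $ma_2$ or $b_1a_3$ gives $\Gamma_2$, and the other contractions are planar. So $F:=F_{\Gamma_2}$ satisfies $\iota F=\pm F$.

In $H^1(\Gamma_2)$, let $z_0$, $z_j$, $r_j$ be the classes of the oriented edges $a_1a_2$, $a_1b_j$, $a_3b_j$. Then $z_0+\cdots+z_3=r_1+r_2+r_3=0$. The map $\iota$ exchanges $z_0$ and $z_1$, fixes $z_2$ and $z_3$, and sends $r_j$ to $-r_j-z_j$ for $j=2,3$. It follows that $(\iota\circ(b_1b_2))^6$ fixes the $z_j$ and $r_3$, and sends $r_2$ to $r_2+z_3$. So $F(z_1,z_2,z_3,r_2,r_3)$ is independent of $r_2$, and by symmetry of $r_3$. Applying $(a_1a_2)$, we see that $F$ is also a polynomial in the $z_j+r_j$. It is therefore a polynomial in $z_0$. Applying $\iota$ gives $F=0$.

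\subsubsection{The cell $R_{10}$}
This is the complement of a star in $A_5^{+3}$. Consider the product of simplicial boundaries
$$\bigwedge_{j=2}^6\partial\langle v_{1j},\ldots,v_{j-1,j}\rangle.$$
It is a 10-cycle whose terms are the complements of the increasing trees of $K_6$, so they are unimodular. Two of these trees are stars. Any other one has two disjoint edges, so it meets at most 14 of the 15 perfect matchings. Its complement then contains three vectors with sum zero, and is not $R_{10}$. Therefore, for $X=\{v_{ij}\}_{i<j\leq5}$, the polynomial $F_X$ is invariant up to sign under all permutations of $e_1,\ldots,e_6$.

Set $e'_i:=e_i+e_6/3$ for $i\leq5$, and $e'_6:=-2e_6/3$. Then $\sum e'_i=0$ and $v_{ij}=e'_i+e'_j+e'_6$, so the permutations of the $e'_i$ stabilize $X$. The product of the reflections $(e_5e_6)$ and $(e'_5e'_6)$ fixes $e_i-e_j$ for $i,j\leq4$. On the plane spanned by $e_5,e_6$, it has determinant 1, it negates $e_5+e_6$, and it is not $-1$. Its square is thus a nontrivial transvection fixing $F_X$. So a nonzero constant vector field kills $F_X$. As the symmetric group acts irreducibly on $L\otimes\Q$, all constant vector fields do, and $F_X=0$.

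\subsection{The resolution}
Lemma \ref{lem:gr}, (\ref{uni}) and Subsection \ref{sub:three} give (\ref{van}) for $n\leq5$, and so (\ref{res}) is exact. Since $\delta$ is injective in ranks $2,\ldots,n$, the iterated brackets of elements of $\mathfrak k_1$ separate the points of $\cL(L)$. These brackets satisfy the shuffle relations, so these relations hold in $\cL(L)$. We get surjections $H_{2n-1}(\cI^{gr})\to\mathcal D(L)\to\cL(L)$. Their composite is bijective for $n\leq4$. For $n=5$ its kernel is spanned by the boundaries $\partial X$ of Subsection \ref{sub:three}, on which all elements of $\mathfrak k_5$ vanish. This proves:

\begin{proposition}\label{prop:res}
For $n\leq5$, the sequence (\ref{res}) is exact, and $\Hom_{G_n}(\Lambda^\bullet\cL,S(L))$ is the depth $n$ part of the Chevalley complex of $\mathfrak k$. For $n\leq4$, one has $\cL=\mathcal D$.
\end{proposition}

\section{Cohomology of $\GL_n(\Z)$ with symmetric power coefficients}\label{sec3}

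We now bound the groups $\Ext^j_{G_n}(\St,S^a)$, by means of weighted cohomology.

\subsection{Small coefficients}
Let $Y_n$ be the locally symmetric orbifold of $G_n$. The Voronoi complex gives $\Ext^j_{G_n}(\St,M)=H_c^{j+n-1}(Y_n,M)$. We need the following values, where $\Q[-i]$ is a line in degree $i$ (\cite{So,LS}):
\begin{gather*}
H_c(Y_2,\Q)=0,\qquad H_c(Y_2,\det)=\Q[-2],\qquad H_c(Y_3,\Q)=\Q[-5],\\
H_c(Y_4,\Q)=\Q[-6],\qquad H_c(Y_3,\Lambda^2L)=\Q[-3].
\end{gather*}
For the last one, inspect the five orbits of cells of rank 3. The cell $\langle e_1,e_2,e_1+e_2,e_3\rangle$ contributes a line. The stabilizers of $K_4$ and of the 4-circuit act irreducibly on $\Lambda^2L$. For the two other cells, a group of sign changes preserves the orientation and has no invariants in $\Lambda^2L$.

The modules $\cL$ of rank 1 and 2 are projective. In rank 3, (\ref{res}) therefore gives $\Ext^j(\cL,S)=H_c^{j+4}(Y_3,S)$ for $j>0$. This vanishes for $j>1$. For $j=1$ it is the space of coinvariants of $S$, so
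\begin{equation}\label{wheel}
\Ext^1_{G_3}(\cL,S)=\Ext^3_{G_3}(\St,S^0)=\Q w,
\end{equation}
for a class $w$ of weight 3.

\subsection{Weighted cohomology}
Let $3\leq n\leq5$ and let $a\geq6$ be even. The strata of the reductive Borel-Serre compactification $\bar Y_n$ are the products $Y_{n_1}\times\cdots\times Y_{n_r}$. By Kostant's theorem, the nilpotent cohomology of $S^a$ along such a stratum is indexed by the ordered partitions $(B_1,\ldots,B_r)$, with $|B_i|=n_i$, of
$$B=\{b,n-2,\ldots,1,0\},\qquad b:=a+n-1.$$
The weighted complex of middle profile \cite{GHM} keeps the partitions for which each proper union $B_1\cup\cdots\cup B_i$ has a larger mean than $B$. Every subset containing $b$ has mean $>n-2$. So there are no ties, and the condition says that $b\in B_1$. The same holds with $B$ replaced by any subset $B'\ni b$. Write $WH(B')$ for the weighted cohomology of $Y_{|B'|}$ with the corresponding coefficients.

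By Nair's theorem \cite{N}, weighted cohomology is weighted $L^2$-cohomology. In the absence of ties it is unchanged by a small shift of the profile in either direction, so $WH(B')$ is a direct summand of $L^2$-cohomology. The latter vanishes when the coefficients are not self-dual for the special linear group (\cite{BC}). If $|B'|\geq3$, the top gap of $B'$ exceeds its bottom gap, so $WH(B')=0$. Next, $WH(\{b\})=\Q$. Finally, $WH(\{b,n-2-l\})$ is cuspidal cohomology of $G_2$. It lies in degree 1, has dimension $\nu_{a+l+2}$ for even $l$, and vanishes for odd $l$.

As $WH(B)=0$, the group $H^i_c(Y_n,S^a)$ is the cohomology of degree $i-1$ of the weighted complex on the boundary. Filter the boundary by the size $r$ of the last block, with pieces $\bar Y_{n-r}\times Y_r$. On such a piece, the weighted complex is a sum of shifted products of weighted complexes on $\bar Y_{n-r}$ with local systems on $Y_r$ (\cite{GHM}), indexed by the subsets $B'\ni b$ of size $n-r$. For $B'=\{b\}$ the local system is trivial. For $B'=\{b,n-2-l\}$ it is the $l$th exterior power of the standard one, placed in degree $l$. Therefore
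$$\dim H_c^i(Y_n,S^a)\leq\dim H_c^{i-1}(Y_{n-1},\Q)+\sum_{l\text{ even}}\nu_{a+l+2}\dim H_c^{i-2-l}(Y_{n-2},\Lambda^l).$$
Inserting the values above gives the following statement. For $n=3,4$ it agrees with \cite{G2,Ho}.

\begin{proposition}\label{prop:coh}
Let $a\geq6$ be even and $k=a+n$. The group $\Ext^j_{G_n}(\St,S^a)$, for $n=3,4,5$, vanishes except possibly when $j=0,3,3$ respectively. Its dimension is then at most $\nu_{k-1}$, $1+\nu_k$, $1+\nu_{k-3}+\nu_{k-1}$ respectively.
\end{proposition}

\section{The generators of depth four}\label{sec4}

Throughout this section $k\geq10$ is even, $L$ has rank 4 unless otherwise stated, $G=G_4$ and $E=S^{k-4}(L)$. We embed $H_1(\ls)[k,4]$ in a Hecke module. We then show that two maps from $\sP_k$ to this module come from parabolic subgroups, so that their injectivity can be tested on eigenforms.

\subsection{The Hecke module}
Set $C:=(\Lambda^2\cL)(L)$, $Z:=C/\delta\cL(L)$ and $\varepsilon:=\mathrm{sgn}\det$. The terms $\Lambda^3\cL$ and $\Lambda^4\cL$ of (\ref{res}) are projective. With Borel-Serre duality, we get for every $G$-module $M$
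$$\cH(M):=\Ext^3_G(\St,M)=\Ext^1_G(Z,M)=H_3(G,M\otimes\varepsilon).$$
In rank 2, duality reads $\Hom_{G_2}(\St,M)=H_1(G_2,M\otimes\varepsilon)$. By (\ref{wheel}), the long exact sequence of $\cL\to C\to Z$ gives
\begin{equation}\label{phi}
0\to H_1(\ls)[k,4]\to\cH(E)\xrightarrow{\phi}\Ext_G^1(C,E)=\Q\,x^{k-4}\otimes w.
\end{equation}

Let $W\subset L$ be a direct summand of rank $r$, with quotient $\bar L$ and stabilizer $Q$, and let $\mathfrak n=\Hom(\bar L,W)$. The group $Q(\Q)$ acts transitively on lattices. So for a $Q(\Q)$-module $M$, the homology of $Q$ is that of $Q(\Q)$ with coefficients in $M\otimes\Q[\text{lattices}]$, and similarly for $G$. Summing over the overlattices of prime index $q$ defines $T_q$, compatibly with connecting maps and with the map from $Q$ to $G$.

If $M$ is algebraic, then $H(Q,M\otimes\varepsilon)$ is naturally the homology of $\GL(W)\times\GL(\bar L)$ with coefficients in $H(\mathfrak n,M)\otimes\varepsilon$. An overlattice enlarges either $W$ or $\bar L$, and each enlargement of $\bar L$ arises $q^r$ times. So $T_q$ acts as $T_q^W+q^rT_q^{\bar L}$. Set $T'_q:=T_q-q-q^2$.

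Let $r=2$. By Kostant's theorem, $-1\in\GL(W)$ acts by $-1$ on $H_1(\mathfrak n,E)$ and $H_3(\mathfrak n,E)$, and $H_2(\mathfrak n,E)$ is the sum of
$$F_1=S^{k-2}(W)\otimes(\det\bar L)^{-1},\qquad F_2=\det W\otimes S^{k-2}(\bar L)\otimes(\det\bar L)^{-2}.$$
Each $F_i$ contributes to $H_3(Q,E\otimes\varepsilon)$ a copy of $\tilde\sP_k$, on which $T'_q$ acts as the classical $T_q$. We call a map $\tilde\sP_k\to\cH(E)$ {\it Hecke equivariant} if it intertwines $T_q$ and $T'_q$. The map $\beta$ given by $F_1$ is an example.

Let $r=1$. The central weight of $\GL(W)$ on $H_j(\mathfrak n,E)$ is $j$ for $j<3$. So the inclusion $S^{k-4}(W)\subset E$ is zero on $H_j(\mathfrak n,-)$ for $j<3$. Since $H_3(\mathfrak n,E)=W^{\otimes(k-1)}\otimes(\det\bar L)^{-1}$, we obtain:

\begin{lemma}\label{lem:eis}
On the image of $\cH(\bigoplus_{\mathrm{rk}\,W=1}S^{k-4}(W))$ in $\cH(E)$, the operator $T'_q$ acts by $1+q^{k-1}$.
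\end{lemma}

\subsection{Lifts with poles}
Set
$$\mathsf s_1=\frac1{2x_1},\qquad\mathsf s_2=\frac1{12}\Big(\frac1{x_1x_2}+\frac1{x_2(x_1-x_2)}\Big).$$
For an even polynomial $f$, set $\xi_f=\{\mathsf s_1,f\}$ and $\rho_f=\{\mathsf s_2,f\}+\frac12\{\mathsf s_1,\xi_f\}$. Explicitly,
\begin{equation}\label{xi}
2\xi_f=\frac{f(x_2)-f(x_2-x_1)}{x_1}+\frac{f(x_1)-f(x_2)}{x_2-x_1}+\frac{f(x_2-x_1)-f(x_1)}{x_2}.
\end{equation}
By \cite{B3}, Section 5, $(f,\xi_f,\rho_f)$ solves the double shuffle equations modulo products in depth $\leq3$; see \cite{FHK} for the comparison with \'Ecalle's lifts. The Jacobi identity gives
\begin{equation}\label{jac}
\{f,\rho_g\}+\{\rho_f,g\}+\{\xi_f,\xi_g\}=\{\mathsf s_2,\{f,g\}\}+\tfrac12\{\mathsf s_1,\{\mathsf s_1,\{f,g\}\}\}.
\end{equation}

Normalize $\sigma_{2j+1}$ so that its depth 1 part is $f=x^{2j}$. By parity, its depth 2 part is $\xi_f$. Write its depth 3 part, which is a polynomial, as $\rho_f+\eta_j$. For $j\geq2$, the rational function $\eta_j$ satisfies the relations of $\mathcal D$. For $j=1$ it satisfies the shuffle relation in the $u_i$, but the one in the $x_i$ holds only up to a nonzero constant, which is the regularization term of $\sigma_3$. The dihedral symmetries are generated by involutions, so they still hold exactly for $\eta_1$.

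For $p=\sum\lambda_{ij}X^{2i}Y^{2j}\in\sP_k$, the element $\frac12\sum\lambda_{ij}\{\sigma_{2i+1},\sigma_{2j+1}\}$ of $\mathfrak{u^m}$ vanishes in depths 2 and 3. By (\ref{jac}), its depth 4 part is
$$\mathsf c(p)=\sum\lambda_{ij}\{x^{2i},\eta_j\}\in\mathfrak d[k,4].$$
This is the map considered in \cite{B2,B3}.

\subsection{A universal class}\label{sub:univ}
Let $W$ be a rank 2 summand of a lattice $L$ of rank 3 or 4, and let $R(W)$ be the span of the functions $1/(vv')$, with $v,v'$ independent in $W$. Let $\Sigma$ be the set of sections $\bar L\to L$. For a line $\ell\subset W$, let $\Sigma_\ell$ be the set of sections taken modulo $\ell$. The residues of an element of $R(W)$ lie in $(\det W)^{-1}$. They determine this element, and the only constraint on them is that their sum vanishes. Taking residues, we get an exact sequence, which defines $D(W)$:
\begin{equation}\label{cousin}
0\to D(W)\to\Q[\Sigma]\otimes R(W)\to\bigoplus_\ell\Q[\Sigma_\ell]\otimes(\det W)^{-1}\to(\det W)^{-1}\to0.
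\end{equation}
Exactness at the third term holds because any two sections are joined by a chain of congruences modulo lines. Set
$$\cA:=\bigoplus_W\Q[\Sigma]\otimes R(W)\otimes\St(\bar L)\ \supset\ \cA^0:=\bigoplus_WD(W)\otimes\St(\bar L).$$

In each term of an Ihara bracket, the two factors depend on complementary summands. So $\rho_f$ is a sum of terms $R\,f(v)$, with $R\in R(W)$ and $L=W\oplus\Z v$. It thus defines an element $\rho$ of $\cA$ in rank 3, independent of $f$. A relation of $\mathcal D$, applied to $\rho_f$, gives a polynomial for each $f=x^{2j}$, $j\geq1$. Take its residue along $\ell$. By Vandermonde's determinant, the coefficient of each $f(v\bmod\ell)$ vanishes. It vanishes for each $W\supset\ell$ separately, because distinct $W$ give distinct poles. Therefore $\rho$ defines an equivariant map $\cL\to\cA/\cA^0$ in rank 3.

In rank 4, define $\gamma:C\to\cA/\cA^0$ by $\gamma(\langle v\rangle\wedge z)=\langle v\rangle\cdot\rho(z)$ on the summands of type $(1,3)$, and by zero on those of type $(2,2)$. We claim that $\gamma\circ\delta=0$. Both sides of (\ref{jac}) are sums of terms $R\,f(v)g(v')$. The identity holds for all $f,g$, and the spaces $R(W)$ are linearly independent. So it remains true in $\cA$ when $f(v)g(v')$ is replaced by $\langle v,v'\rangle$. The right-hand side becomes zero, by the three-term relation in $\St$. The term $\{\xi_f,\xi_g\}$ lands in $\cA^0$, by (\ref{xi}). The two other terms give $\pm2\gamma\circ\delta$. This proves the claim.

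Thus $\gamma$ is defined on $Z$, and it has a connecting class $\partial\gamma\in\cH(\cA^0)$. An element $p\in\tilde\sP_k$ maps $\St(\bar L)$ to $S^{k-2}(\bar L)$. Hence it maps $\cA$ to rational functions, and $\cA^0$ to $E$. Let $\mathsf c'(p)\in\cH(E)$ be the image of $\partial\gamma$.

By Shapiro's lemma, $\cH(\cA^0)=H_3(Q,D(W)\otimes\St(\bar L)\otimes\varepsilon)$. Tensor (\ref{cousin}) with $\St(\bar L)\otimes\varepsilon$. The second term is induced from $\GL(W)\times\GL(\bar L)$, so its $H_3$ vanishes. The third term is induced from an extension of $\{\pm1\}^2\times\GL(\bar L)$ by $\Z^3$, so its $H_4$ can only come from $H_3(\Z^3)$. The reflection of $W$ fixing $\ell$ acts by $-1$ on $H_3(\Z^3)$ and trivially on the coefficients, so this $H_4$ vanishes too. Hence $\partial\gamma$ is the image, under two connecting maps, of an element of
$$H_5(Q,(\det W)^{-1}\otimes\St(\bar L)\otimes\varepsilon)=\mathrm{End}_{G_2}(\St)=\Q.$$
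The last equality is a special case of (\ref{rigid}) below.

Consequently $\mathsf c'$ is a scalar multiple of the map
$$\tilde\sP_k=H_5(Q,(\det W)^{-1}\otimes S^{k-2}(\bar L)\otimes\varepsilon)\to H_3(Q,E\otimes\varepsilon)\to\cH(E)$$
deduced from (\ref{cousin}). This map is unchanged if we allow rational sections in (\ref{cousin}), and all modules and morphisms are then $Q(\Q)$-equivariant. As $\Lambda^4\mathfrak n\otimes(\det W)^{-1}\otimes S^{k-2}(\bar L)=F_2$, we conclude:

\begin{lemma}\label{lem:c}
The map $\mathsf c':\tilde\sP_k\to\cH(E)$ is Hecke equivariant.
\end{lemma}

\subsection{The motivic generators}
In rank 3, let $\mathcal R$ be the kernel of $\mathcal F\to\cL$. The restriction of $\eta_1$ to $\mathcal R$ is an invariant linear form $\theta$. Its class in $\Ext^1(\cL,\Q)=\Q w$ is nonzero: adding a nonzero constant to $\eta_1$ would destroy the shuffle relation in the $u_i$. We normalize $w$ to be this class. Let $\lambda(p)$ be the coefficient of $X^{k-4}Y^2$ in $p$. By (\ref{wheel}) and the definition of $\gamma$,
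\begin{equation}\label{phic}
\phi(\mathsf c'(p))=-\lambda(p)\,x^{k-4}\otimes w.
\end{equation}

Let $\tilde C$ be the projective module obtained from $C$ by replacing $\cL$ with $\mathcal F$. The kernel $K$ of $\tilde C\to Z$ is spanned by $\delta\mathcal F(L)$ and by the spaces $\langle v\rangle\wedge\mathcal R$. Classes in $\cH(M)$ are represented by equivariant maps $K\to M$. Consider the map $\tilde C\to\bigoplus_v\mathcal F(L/\Z v)$ which sends $\langle v\rangle\wedge z$ to $z\bmod v$, and is zero in type $(2,2)$. By (\ref{delta}) it kills $\delta\mathcal F(L)$. Following it with $\theta$, we get a map $K\to\bigoplus_v\Q v^{k-4}$. Let $\kappa\in\cH(E)$ be the resulting class. Then $\phi(\kappa)=x^{k-4}\otimes w$, and by Lemma \ref{lem:eis}, $\kappa$ has the eigenvalues of $r_\infty$.

For $p\in\sP_k$, the map $\sum\lambda_{ij}x^{2i}\otimes\eta_j$ on $\tilde C$ lifts the specialization of $-\gamma$. Its restriction to $K$ therefore represents $-\mathsf c'(p)$. This restriction equals $\pm\mathsf c(p)$ on $\delta\mathcal F(L)$, and $\lambda(p)v^{k-4}\theta$ on $\langle v\rangle\wedge\mathcal R$. Hence
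\begin{equation}\label{cc}
-\mathsf c'(p)=\pm[\mathsf c(p)]+\lambda(p)\kappa.
\end{equation}

Since $\lambda(r_f)\neq0$, Lemma \ref{lem:c} and (\ref{phic}) show that the $\mathsf c'(r_f)$ and $\kappa$ are nonzero eigenvectors with distinct systems of eigenvalues. By Proposition \ref{prop:coh}, they form a basis. In particular $\mathsf c'(r_\infty)\in\Q\kappa$. By (\ref{cc}), the classes $[\mathsf c(p_f)]$ are then independent, and by (\ref{phi}) they span $H_1(\ls)[k,4]\otimes\mathbb C$. This establishes:

\begin{proposition}\label{prop:c}
The space $\cH(E)\otimes\mathbb C$ is a sum of $1+\nu_k$ eigenlines with distinct systems of eigenvalues, and $\phi$ vanishes on none of them. The map $\mathsf c$ induces an isomorphism $\sP_k\to H_1(\ls)[k,4]$.
\end{proposition}

\subsection{The exceptional generators}
For $W$ of rank 2, let $\mathcal K^d_W$ be the space of homogeneous elements of degree $d$ of the fraction field of $S(W)$. Use the exact sequence $0\to\St\to\Q[\mathbb P^1(\Q)]\to\Q\to0$ and the vanishing of $H_2(G_2,-)$. They show that $H_1(G_2,\St\otimes\mathcal K_W^0\otimes\varepsilon)$ embeds in the invariants of a unipotent subgroup in $\mathcal K^0_W$, which are the constants. Thus
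\begin{equation}\label{rigid}
\Hom_{G_2}(\St,\St\otimes\mathcal K^0_W)=\Q\cdot\mathrm{id}.
\end{equation}

Replace $p(v,v')$ by $\langle v,v'\rangle$ in (\ref{def:e}). This gives an element $\mathbf e$ of $\bigoplus_W\St(W)\otimes(\mathcal K_W^{-3}\cdot L)$. We check that it satisfies the relations of $\mathcal D$. It is even, so it suffices to see that it is a cyclic Lie element, both as a function of the order of the vertices and as a function of the order of the sides.

Consider the vertices. The first term of (\ref{def:e}) has the symmetries of $[[y_{i-1},y_i],[y_{i+1},y_{i+2}]]$. The second term is a product of two factors. One is antisymmetric in two vertices. The other is a function of the three remaining vertices which is invariant under reversal and has zero cyclic sum. Both factors are Lie elements.

Consider the sides. Fix two of them, $a$ and $b$, so that $a+b$ is minus the sum of the three others. For a third side $c$, collect the coefficients of $c\,\langle a,b\rangle/(ab(a+b))$. Read each cyclic order starting after $a$, and write $z$ for either remaining side. The result is
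$$bzcz-cbzz-zbcz-zbzc+czbz+zcbz+zzbc-zczb=-[z,[c,[z,b]]],$$
which is a Lie element.

So $\mathbf e$ has a class in $H_3(Q,\St(W)\otimes(\mathcal K_W^{-3}\cdot L)\otimes\varepsilon)$. For $p\in\sP_k$, its specialization takes values in the modules $M_W:=S^{k-5}(W)\cdot L\subset E$. It gives a class $e_p\in H_3(Q,M_W\otimes\varepsilon)$, whose image in $\cH(E)$ is $[\mathsf e(p)]$.

For all these modules $M$, the homology of $Q$ is that of its Levi subgroup with coefficients in the complex $\Lambda^\bullet\mathfrak n\otimes M$. Let $z_1,z_2$ be a basis of a complement of $W$. For $m\in\mathcal K^d_W\cdot L$, define
$$\omega(n_1\wedge n_2\otimes m)=m|_{z_1=z_2=0}\cdot\det(n_i(z_j))\otimes(z_1\wedge z_2)^{-1}\in\mathcal K_W^{d+3}\otimes(\det\bar L)^{-1}.$$
This map is Levi equivariant, and it kills boundaries by Cramer's rule. By (\ref{rigid}), it sends the class of $\mathbf e$ to a multiple of the identity. Hence it sends $e_p$ to the same multiple of $p$. Now $F_1$ occurs exactly once in $\Lambda^2\mathfrak n\otimes M_W$, and $F_2$ does not occur. So the composite $\Lambda^2\mathfrak n\otimes M_W\to\Lambda^2\mathfrak n\otimes E\to F_1\oplus F_2$ is a multiple of $\omega$. It follows that there is a scalar $\alpha$ with
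$$[\mathsf e(p)]=\alpha\beta(p)\quad\text{for all }p\in\sP_k.$$

Assume $\nu_k>0$. The linear form $\phi\circ\alpha\beta$ vanishes on $\sP_k$, so it is a multiple of $p\mapsto p(1,0)$. If this multiple is nonzero, then $\alpha\beta$ kills no eigenvector of $\tilde\sP_k\otimes\mathbb C$, and is injective. If it is zero, then $\alpha\beta=0$ by Proposition \ref{prop:c}, so every $\mathsf e(p)$ lies in $[\ls,\ls]$.

We exclude the second case. By Propositions \ref{prop:res} and \ref{prop:coh} (or by \cite{G2}), $\ls_2$ and $\ls_3$ are generated by $\ls_1$. A bracket of two elements $f,g\in\ls_1$ is, up to sign, the determinant with rows $(1,f(u_i),g(u_i))$. It vanishes when all $y_i$ lie in $\{0,1,2\}$, since two of the $|u_i|$ are then equal. By (\ref{delta}), every element of $[\ls,\ls]$ of depth 4 vanishes at such points. But the value of $\mathsf e(p_f)$ at $y=(0,0,0,1,2)$ is $\pm p_f(2,1)/2$, which is nonzero by (\ref{manin}). Therefore:

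\begin{proposition}\label{prop:e}
The map $\mathsf e$ induces an isomorphism $\sP_k\to H_1(\ls)[k,4]$.
\end{proposition}

\begin{remark}
Comparing the values of $\phi$ on $\mathsf c'(r_f)$ and $\beta(r_f)$ gives
$$\mathsf c(p_f)\equiv c_k\,\frac{L(f,k-3)}{L(f,k-1)}\,\mathsf e(p_f)\mod[\ls,\ls],$$
where $c_k\neq0$ depends only on $k$. A relation of this kind between the two maps was conjectured by Yasuda, as reported in \cite{B2}.
\end{remark}

\section{Homology in depth at most five}\label{sec5}

We combine the previous sections to compute $H(\ls)$, and then pass to the other Lie algebras.

\subsection{A spectral sequence}
Fix $3\leq n\leq5$ and a weight $k=a+n$. By parity and Subsection \ref{sub:HC}, we may assume that $a\geq6$ is even. The resolution (\ref{res}) gives
$$E_1^{i,j}=\Ext^j_{G_n}(\Lambda^i\cL,S^a)\ \Longrightarrow\ \Ext^{n-i+j}_{G_n}(\St,S^a),$$
with $d_r$ of bidegree $(-r,1-r)$ and $E_2^{i,0}=H_i(\mathfrak k)[k,n]$. A term with $j>0$ requires a factor of rank $\geq3$, so it has $i\leq n-2$. The only higher differential which can reach the row $j=0$ is therefore $d_2:E_2^{3,1}\to E_2^{1,0}$, for $n=5$. Recall also that $H(\mathfrak k)=H(\ls)\otimes\Lambda(\sigma_1)$.

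For $n=3$, the subspace $\sigma_1\wedge\sP_{k-1}$ of $H_3(\mathfrak k)$ attains the bound of Proposition \ref{prop:coh}. So $\ls$ has no homology in depth 3. For $n=4$, the same proposition shows that only $H_1$ can be nonzero, and this group is given by Section \ref{sec4}.

\subsection{Depth five}
Let $n=5$. By (\ref{wheel}), $E_1^{3,1}$ is the weight $k$ part of $\Lambda^2\mathfrak k_1\otimes w$. One component of $d_1$ is the bracket, so $E_2^{3,1}\subset\tilde\sP_{k-3}\otimes w$. We show that all of this space survives.

The edge map $\Ext^3(\St,S^a)\to E_1^{3,1}$ is the restriction to $\langle v_1,v_2\rangle\cdot\St(L')$, where $L=\Z v_1\oplus\Z v_2\oplus L'$. Splitting an apartment in all possible ways defines the coproduct (\cite{AMP,BCGP})
$$\St(L)\to\bigoplus_{\mathrm{rk}\,W=2}\St(W)\otimes\St(L/W).$$
For $p\in\tilde\sP_{k-3}$, pull back the class $p\otimes w$ along this map, and restrict it to $\langle v_1,v_2\rangle\cdot\St(L')$. The term $W=\Z v_1\oplus\Z v_2$ contributes $p\otimes w$. The other terms factor through the sum of the modules $\St(W')\otimes\St(L'/W')$, where $W'=W\cap L'\neq0$. On these, the pullback of $w$ is inflated from $\Ext^3_{\GL(L'/W')}(\St,\Q)$, which vanishes because the rank is at most 2.

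Hence $E_2^{3,1}=E_\infty^{3,1}$, this space has dimension $1+\nu_{k-3}$, and $d_2$ vanishes on it. Proposition \ref{prop:coh} now gives $H_i(\mathfrak k)[k,5]=0$ for $i\neq2$, and $\dim H_2(\mathfrak k)[k,5]\leq\nu_{k-1}$. By Proposition \ref{prop:c}, the subspace $\sigma_1\wedge H_1(\ls)[k-1,4]$ attains this bound. So $\ls$ has no homology in depth 5.

\subsection{The four Lie algebras}
By the above and Proposition \ref{prop:c}, $\ls$ is generated in depth $\leq5$ by $\ls_1$ and $\mathsf c(\sP)$. These lie in $\mathfrak d$, so the inclusions (\ref{four}) are equalities in this range. By Proposition \ref{prop:e}, in depth $\leq5$ the morphism $\varphi$ is bijective on $H_1$ and surjective on $H_2$. A morphism of positively graded Lie algebras with these properties up to some degree is bijective up to that degree (compare \cite{EL}, Section 4). Finally, the Euler characteristic of the Chevalley complex is the inverse of the Hilbert series of the enveloping algebra. We arrive at:

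\begin{theorem}\label{thm:five}
In depth $\leq5$ and in all weights:
\begin{enumerate}
\item[(a)] the four Lie algebras (\ref{four}) coincide, and $\varphi$ identifies them with $\mathfrak M$;
\item[(b)] each of them satisfies $\mathrm{HC}$ i), ii), iii) and the Broadhurst-Kreimer formula (\ref{BK}).
\end{enumerate}
In particular the exceptional elements are motivic, so that $\varphi(\mathfrak M)\subset\mathfrak d$ in all depths.
\end{theorem}

\begin{remark}
The Hilbert series of $\mathfrak d_4$ and $\mathfrak d_5$ are thus
\begin{gather*}
\tfrac14\big(\mathbb O^4-\mathbb O(s^2)^2\big)-\mathbb O^2\mathbb S+\tfrac12\big(\mathbb S^2+\mathbb S(s^2)\big)+\mathbb S,\\
\tfrac15\big(\mathbb O^5-\mathbb O(s^5)\big)-\mathbb O^3\mathbb S+\mathbb O\mathbb S^2+\mathbb O\mathbb S.
\end{gather*}
As $\mathfrak M_0$ is a retract of $\mathfrak M$, the group $H_3(\mathfrak M_0)$ vanishes in depth $\leq5$. In \cite{EL} this was obtained in depth $\leq3$.
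\end{remark}

\section{Homological conjecture and koszulity in all depths}\label{sec6}

The inclusion $\varphi(\mathfrak M)\subset\mathfrak d$ allows us to bring the freeness of $\mathfrak{u^m}$ to bear on each of the Lie algebras (\ref{four}), including $\ls$.

\subsection{From $H_2$ to injectivity}
Let $\mathfrak a$ be one of these Lie algebras, and assume $\mathrm{HC}(\mathfrak a)$ ii). Choose a bigraded subspace $V\subset\mathfrak a$ lifting the part of $H_1(\mathfrak a)$ of depth $\geq6$. By Theorem \ref{thm:five}, $\varphi$ extends to a morphism $\mathfrak M*\mathbb L(V)\to\mathfrak a$ which is bijective on $H_1$. By assumption it is surjective on $H_2$, so it is an isomorphism. Hence $\varphi$ is injective. Moreover $H_i(\mathfrak a)=H_i(\mathfrak M)$ for $i\geq2$, by the formula for the homology of a free product (\cite{EL}, Section 6).

\subsection{From injectivity to koszulity}
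Now assume only that $\varphi$ is injective. We use the Golod-Shafarevich argument, in the form given by Anick \cite{An}. The presentation of $U:=U(\mathfrak M)$ gives an exact sequence
$$0\to J\to U\otimes\sP\{2\}\to U\otimes(\ls_1\oplus\sP\{4\})\to U\to\Q\to0,$$
which defines $J$. Take Hilbert series with respect to the weight alone. The two copies of $\sP$ cancel, and we get
$$h_U=\frac{1+h_J}{1-\mathbb O}.$$
On the other hand, $U$ embeds in $U(\mathfrak d)$, whose series is $1/(1-\mathbb O)$ because $\mathfrak{u^m}$ is free. All coefficients are nonnegative, so $J=0$ and $U=U(\mathfrak d)$.

Therefore $\mathfrak M\simeq\mathfrak d$, and $H_i(\mathfrak M)=0$ for $i\geq3$. The same vanishing holds for the retract $\mathfrak M_0$. The groups $H_1(\mathfrak M_0)$ and $H_2(\mathfrak M_0)$ lie in depths 1 and 2, so $U(\mathfrak M_0)$ is Koszul. Altogether:

\begin{theorem}\label{thm:main}
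Let $\mathfrak a$ be any of the Lie algebras (\ref{four}).
\begin{enumerate}
\item[(a)] If $\mathrm{HC}(\mathfrak a)$ ii) holds, then $\mathrm{HC}(\mathfrak a)$ iii) holds and $U(\mathfrak M_0)$ is Koszul. Moreover, $\mathrm{HC}(\mathfrak d)$ and the motivic Broadhurst-Kreimer conjecture then hold in all depths.
\item[(b)] The whole of $\mathrm{HC}(\mathfrak a)$ is equivalent to the bijectivity of $\varphi:\mathfrak M\to\mathfrak a$.
\item[(c)] The whole of $\mathrm{HC}(\mathfrak d)$ is equivalent to its part ii), and also to the injectivity of the explicit morphism $\varphi:\mathfrak M\to\ls$.
\end{enumerate}
\end{theorem}

\begin{remark}
The bound 5 in Theorem \ref{thm:five} arises first in Section \ref{sec2}. In arbitrary rank, (\ref{van}) is a rational form of Rognes' connectivity conjecture for $\Z$ (\cite{MPW}), and generation by polygons corresponds to a conjecture of \cite{CRR}. We do not know how to prove these statements. Rognes' conjecture has recently been disproved for several Euclidean domains \cite{X}.
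\end{remark}

\begin{thebibliography}{BCGP}
\bibitem[An]{An} D. Anick, {\it Non-commutative graded algebras and their Hilbert series}, J. Algebra 78 (1982).
\bibitem[AGM]{AGM} A. Ash, P. Gunnells, M. McConnell, {\it Resolutions of the Steinberg module for $GL(n)$}, J. Algebra 349 (2012).
\bibitem[AMP]{AMP} A. Ash, J. Miller, P. Patzt, {\it Hopf algebras, Steinberg modules, and the unstable cohomology of $SL_n\Z$}, preprint (2024).
\bibitem[BC]{BC} A. Borel, W. Casselman, {\it $L^2$-cohomology of locally symmetric manifolds of finite volume}, Duke Math. J. 50 (1983).
\bibitem[BK]{BK} D. Broadhurst, D. Kreimer, {\it Association of multiple zeta values with positive knots via Feynman diagrams up to 9 loops}, Phys. Lett. B 393 (1997).
\bibitem[B1]{B1} F. Brown, {\it Mixed Tate motives over $\Z$}, Ann. of Math. 175 (2012).
\bibitem[B2]{B2} F. Brown, {\it Depth-graded motivic multiple zeta values}, Compos. Math. 157 (2021).
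\bibitem[B3]{B3} F. Brown, {\it Zeta elements in depth 3 and the fundamental Lie algebra of the infinitesimal Tate curve}, Forum Math. Sigma 5 (2017); arXiv:1504.04737.
\bibitem[BCGP]{BCGP} F. Brown, M. Chan, S. Galatius, S. Payne, {\it Hopf algebras in the cohomology of $\mathcal A_g$, $GL_n(\Z)$, and $SL_n(\Z)$}, preprint (2024).
\bibitem[CRR]{CRR} S. Charlton, D. Radchenko, D. Rudenko, {\it Multiple polylogarithms and the Steinberg module}, preprint (2025).
\bibitem[EL]{EL} B. Enriquez, P. Lochak, {\it Homology of depth-graded motivic Lie algebras and koszulity}, arXiv:1407.4060.
\bibitem[FHK]{FHK} H. Furusho, M. Hirose, N. Komiyama, {\it Notes on Ecalle's and Brown's solutions to the double shuffle relations modulo products}, arXiv:2601.03828.
\bibitem[G1]{G1} A. Goncharov, {\it Multiple polylogarithms, cyclotomy and modular complexes}, Math. Res. Lett. 5 (1998).
\bibitem[G2]{G2} A. Goncharov, {\it The dihedral Lie algebras and Galois symmetries of $\pi_1^{(l)}(\mathbb P^1-(\{0,\infty\}\cup\mu_N))$}, Duke Math. J. 110 (2001).
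\bibitem[G3]{G3} A. Goncharov, {\it Motivic fundamental group of $\mathbb G_m-\mu_N$ and modular manifolds}, arXiv:1910.10321.
\bibitem[GHM]{GHM} M. Goresky, G. Harder, R. MacPherson, {\it Weighted cohomology}, Invent. Math. 116 (1994).
\bibitem[Ho]{Ho} I. Horozov, {\it Cohomology of $GL_4(\Z)$ with non-trivial coefficients}, arXiv:math/0611847.
\bibitem[IKZ]{IKZ} K. Ihara, M. Kaneko, D. Zagier, {\it Derivation and double shuffle relations for multiple zeta values}, Compos. Math. 142 (2006).
\bibitem[J]{J} J. Jonsson, {\it On the topology of simplicial complexes related to 3-connected and Hamiltonian graphs}, J. Combin. Theory Ser. A 104 (2003).
\bibitem[LS]{LS} R. Lee, R. Szczarba, {\it On the torsion in $K_4(\Z)$ and $K_5(\Z)$}, Duke Math. J. 45 (1978).
\bibitem[Li]{Li} J. Li, {\it The depth structure of motivic multiple zeta values}, arXiv:1710.06135.
\bibitem[Ma]{Ma} J. Martinet, {\it Perfect lattices in Euclidean spaces}, Springer, 2003.
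\bibitem[MV]{MV} M. Melo, F. Viviani, {\it Comparing perfect and 2nd Voronoi decompositions: the matroidal locus}, Math. Ann. 354 (2012).
\bibitem[MPW]{MPW} J. Miller, P. Patzt, J. Wilson, {\it On rank filtrations of algebraic K-theory and Steinberg modules}, preprint (2023).
\bibitem[N]{N} A. Nair, {\it Weighted cohomology of arithmetic groups}, Ann. of Math. 150 (1999).
\bibitem[Ox]{Ox} J. Oxley, {\it Matroid theory}, 2nd ed., Oxford University Press, 2011.
\bibitem[So]{So} C. Soul\'e, {\it The cohomology of $SL_3(\Z)$}, Topology 17 (1978).
\bibitem[V]{V} K. Vogtmann, {\it Local structure of some $Out(F_n)$-complexes}, Proc. Edinburgh Math. Soc. 33 (1990).
\bibitem[W1]{W1} T. Willwacher, {\it The triconnected Kontsevich graph complex}, preprint (2025).
\bibitem[W2]{W2} T. Willwacher, {\it The Deligne--Drinfeld conjecture after OpenAI}, arXiv:2610.15592.
\bibitem[X]{X} {\it Counterexamples to Rognes' connectivity conjecture}, arXiv:2612.16744.
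\bibitem[Z]{Z} D. Zagier, {\it Hecke operators and periods of modular forms}, Israel Math. Conf. Proc. 3 (1990).
\end{thebibliography}

\end{document}
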